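\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\sirr}{stab.irr}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\title[Degree of irrationality in every dimension]{Degree of irrationality for hypersurface sections in every dimension}
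\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the intersection of a complex projective variety $V$ with a very general hypersurface of degree $d.$ The usual lower bounds for the degree of irrationality of $X$ need $d$ to be large compared with the dimension. We prove the bound $\min(\gamma,d-1)$ in every dimension, where $\gamma$ is the gonality of a general curve section of $V.$ It is sharp, and it holds for the stable degree of irrationality too. As a consequence, a very general complete intersection of $r$ quadrics and a hypersurface of degree $3\le d\le 2^{r-1}+1$ has degree of irrationality exactly $d-1$ in all large dimensions.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about measuring how far a complex variety is from being rational. For a curve the classical measure is the gonality, which extends to higher dimensions in the following way.

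\begin{definition}
The \emph{degree of irrationality} $\irr(X)$ of an $n$-dimensional variety $X$ is the least degree of a dominant rational map $X\dashrightarrow \P^n.$ The \emph{stable degree of irrationality} is $\sirr(X)=\min_{a\ge 0}\irr(X\times\P^a).$
\end{definition}

Thus $\irr(X)=1$ means that $X$ is rational, and $\sirr(X)=1$ means that it is stably rational. Upper bounds come from explicit maps. For instance, projecting a smooth hypersurface of degree $d\ge2$ from one of its points gives $\irr(X)\le d-1.$ The difficulty lies in proving lower bounds, see \cite{CM} for a survey.

\subsection{Large degree}
When the canonical bundle is positive enough, this projection can't be improved \cite{BDELU}.

\begin{theorem}[Bastianelli, De Poi, Ein, Lazarsfeld and Ullery]
A very general hypersurface $X\subset\P^{n+1}$ of degree $d\ge 2n+1$ has $\irr(X)=d-1.$
\end{theorem}

Yang \cite{Yang} showed that also $\sirr(X)=d-1$ when $d\ge 2n+2.$ Stapleton and Ullery \cite{SU} computed $\irr(X)$ for hypersurfaces of large degree in several other varieties, among them quadrics, intersections of two quadrics and products of projective spaces.

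\subsection{Large dimension}
We consider the opposite situation, where the degrees are fixed and the dimension grows. Complete intersections are then Fano, and they carry no holomorphic forms. Chen and Stapleton \cite{CS} proved that Fano hypersurfaces can nevertheless have arbitrarily large degree of irrationality, using Koll\'ar's reduction to positive characteristic \cite{Kollar}. Their bound was extended to complete intersections by Braune and Yoshino \cite{BY} and was recently sharpened by Fiammengo \cite{Fiammengo}.

\begin{theorem}[Fiammengo]
For $n\ge 3$ and $d\ge2,$ a very general hypersurface $X\subset \P^{n+1}$ of degree $d$ satisfies
\[
\irr(X)\ge \max_{p\le d\textnormal{ prime}}\min\left(p,\ (p+1)\lfloor d/p\rfloor-n\right).
\]
\end{theorem}

This says nothing once $n\ge 3d/2.$ For unbounded $n$ even the inequality $\sirr(X)\ge2$ is very recent. Building on Schreieder's work \cite{Schreieder}, it was proved by Hotchkiss \cite{Hotchkiss} for $d\ge5$ and by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} for $d=4.$ Liang and Xu \cite{LX} treated complete intersections with an equation of degree at least four.

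We prove a bound in which the dimension plays no role and the ambient variety is arbitrary.

\begin{theorem}\label{thm:main}
Let $V\subset\P^N$ be a projective variety of dimension at least three, and let $\gamma$ be the gonality of a general linear section of $V$ of dimension one. If $X$ is the intersection of $V$ with a very general hypersurface of degree $d\ge3,$ then
\[
\irr(X)\ge\sirr(X)\ge\min(\gamma,d-1).
\]
\end{theorem}

This determines the degree of irrationality exactly for families of Fano varieties of unbounded dimension.

\begin{corollary}\label{cor:ci}
Let $X\subset\P^{n+r+1}$ be a very general complete intersection of $r$ quadrics and a hypersurface of degree $d,$ where $3\le d\le 2^{r-1}+1.$ If
\begin{equation}\label{eq:planes}
(r+1)(n+1)\ge r\binom{r+2}{2}+\binom{d+r}{r}
\end{equation}
then $\irr(X)=\sirr(X)=d-1.$
\end{corollary}

\begin{corollary}\label{cor:product}
Let $X\subset\P^a\times\P^b$ be a very general hypersurface of bidegree $(e,d),$ where $a\ge2$ and $e\ge d\ge3.$ If $b\ge d^a$ then $\irr(X)=\sirr(X)=d-1.$
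\end{corollary}

\subsection{Examples}
Here are some special cases, the last of which shows the limits of the result.
\begin{itemize}
\item A very general complete intersection of type $(2,2,2,5)$ has degree of irrationality $4$ in every dimension $n\ge 21.$
\item A general complete intersection of fixed type and large dimension is unirational \cite{PS}. So by corollary \ref{cor:ci}, every positive integer occurs as $\irr(X)=\sirr(X)$ for a unirational Fano manifold $X$ of Picard number one.
\item For $V=\P^{n+1}$ we have $\gamma=1$ and theorem \ref{thm:main} is empty. Applying theorem \ref{thm:detailed} below to the quadratic Veronese embedding gives only the bound $\min(2^{n-1},\lfloor d/2\rfloor-1)$ for a very general hypersurface of degree $d.$ We do not determine the exact value in this case.
\end{itemize}

\subsection{Structure of the paper}
Section 2 contains the proofs of the two corollaries, the three propositions on which the theorem rests and an outline of the method. The propositions are combined in section 3. After some preparation on cycles and curves in section 4, they are proved in turn in sections 5, 6 and 7.

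\section{Proof of corollaries and statement of propositions}

Varieties are integral and subvarieties are closed. The ground field is $\C$ unless another field of characteristic zero is indicated. The gonality $\gon(C)$ of a curve over a field $F$ always means that of the smooth projective model of a component of $C_{\overline F}.$ It is unchanged by extending $F,$ and $\gon(C')\le\gon(C)$ whenever $C$ dominates $C'.$

\subsection{Proof of corollaries \ref{cor:ci} and \ref{cor:product}}
We will use a slightly stronger form of theorem \ref{thm:main}.

\begin{theorem}\label{thm:detailed}
Let $V\subset\P^N$ be a projective variety of dimension $n+1\ge3.$ Let $B\subset V$ be a curve contained in $n$ hyperplanes which meet $V$ transversally at some point of $B$ where $V$ is smooth. Let $d\ge3,$ let $L$ be a line bundle on $V$ with $L(-d)$ globally generated and let $X\in|L|$ be very general. Then for any variety $Y$ of dimension $n-1$ and any $a\ge0,$ every dominant rational map
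\[
X\times\P^a\dashrightarrow Y\times\P^{a+1}
\]
has degree at least $\min(\gon(B),d-1).$
\end{theorem}

Theorem \ref{thm:main} is the case where $L=\cO_V(d),$ $Y=\P^{n-1}$ and $B$ is a general curve section. The case $a=0$ bounds the degree of any dominant map from $X$ to a ruled variety of the same dimension.

\begin{proof}[Proof of corollary \ref{cor:ci}]
Lazarsfeld showed that a smooth complete intersection curve of type $2\le e_1\le\ldots\le e_r$ has gonality at least $(e_1-1)e_2\cdots e_r,$ see \cite[Exercise 4.12]{Lazarsfeld}. The intersection $V$ of the $r$ quadrics therefore has $\gamma\ge2^{r-1}\ge d-1,$ and theorem \ref{thm:main} gives the lower bound.

By \cite[Th\'eor\`eme 2.1]{DM}, the zero locus of $s$ forms of degrees $d_i$ in $\P^N$ contains an $r$-plane provided that $(r+1)(N-r)\ge\sum_i\binom{d_i+r}{r}$ and $N\ge 2r+s.$ In our case the first condition is \eqref{eq:planes}. The second reads $n\ge2r,$ and it follows from the first because $r\ge2.$ So $X$ contains an $r$-plane $\Lambda.$

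The $(r+1)$-planes $\Pi\supset\Lambda$ are parametrized by $\P^n.$ On such a $\Pi,$ divide the equations of $X$ by the equation of $\Lambda.$ The quotients have degrees $1,\ldots,1,d-1$ and define a nonempty scheme $R_\Pi.$ A point $x\in\Lambda$ lies on $R_\Pi$ exactly when $\Pi$ is contained in the projective tangent space of $X$ at $x.$ Since $X$ is smooth, the planes $\Pi$ for which such a point exists form a family of dimension at most $r+(n-r-1)<n.$ A general $R_\Pi$ thus misses the hyperplane $\Lambda\subset\Pi,$ so it is finite of degree $d-1.$ Hence projection from $\Lambda$ is a dominant map $X\dashrightarrow\P^n$ of degree $d-1.$
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:product}]
Take $V=\P^a\times\P^b$ in its Segre embedding, with coordinates $x_i$ and $y_j$ on the factors. Let $B$ be the smooth curve cut out on $\P^2\times\P^b=\{x_3=\ldots=x_a=0\}$ by $b+1$ general bilinear forms. These forms, together with $x_3y_0,\ldots,x_ay_0,$ meet $V$ transversally at a general point of $B.$ The image of $B$ in $\P^2$ is defined by the determinant of a general matrix of linear forms of size $b+1,$ so it is a smooth curve of degree $b+1.$ Such a curve has gonality $b$ by Max Noether's theorem. Therefore $\gon(B)\ge b\ge d-1,$ and theorem \ref{thm:detailed} gives the lower bound.

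The generic fiber of $X\to\P^a$ is a smooth hypersurface of degree $d$ in more than $d^a$ variables, so it has a rational point by the Tsen--Lang theorem. Projecting from this point gives a map of degree $d-1$ to $\P^a\times\P^{b-1}.$
\end{proof}

\subsection{Three propositions}
For a morphism $p,$ we define $p_*$ on cycles by the usual formula whether or not $p$ is proper. We write $\Gamma\ge\Gamma'$ when $\Gamma-\Gamma'$ is effective.

\begin{definition}
A \emph{correspondence} on an $n$-dimensional variety $X$ is an $n$-cycle $\Gamma$ on $X\times X.$ Its \emph{degree} is defined by $p_*\Gamma=\deg(\Gamma)[X],$ where $p$ is the first projection. It is \emph{degenerate} if none of its components dominates both factors. The diagonal is denoted by $\Delta.$
\end{definition}

\begin{definition}
A \emph{$\delta$-relation} on $X$ is an equality of correspondences
\begin{equation}\label{eq:relation}
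\Gamma=\Gamma_0+\sum_i\dv(\varphi_i)
\end{equation}
with the following properties:
\begin{itemize}
\item $\Gamma\ge\Delta$ and $\deg(\Gamma)\le\delta,$
\item $\Gamma_0$ is degenerate,
\item each $\varphi_i$ is a nonzero rational function on a subvariety $T_i\subset X\times X$ whose generic fiber over the first factor is a curve of gonality at most $\delta.$
\end{itemize}
\end{definition}

A $\delta$-relation on $X$ restricts to one on any nonempty open subset. It is the only consequence of a map of low degree that we will need.

\begin{proposition}[Maps give relations]\label{prop:relation}
Let $X$ be a projective variety of dimension $n\ge1.$ If $\dim Y=n-1$ and there is a dominant rational map $X\times\P^a\dashrightarrow Y\times\P^{a+1}$ of degree $\delta,$ then $X$ has a $\delta$-relation.
\end{proposition}

For the rest of the paper fix $n$ and $d$ as in theorem \ref{thm:detailed} and put $m=d-1.$ For $1\le l\le n$ let
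\[
\phi_l=y_1^m+y_1y_2^m+\ldots+y_{l-1}y_l^m,\qquad W_l=\{\phi_l=1\}\subset\A^l.
\]
The integers $a_j=m^{n-1}-m^{n-2}+\ldots+(-1)^{j-1}m^{n-j}$ satisfy $ma_1=m^n$ and $a_{j-1}+ma_j=m^n,$ so
\begin{equation}\label{eq:weights}
\phi_l(\tau^{a_1}y_1,\ldots,\tau^{a_l}y_l)=\tau^{m^n}\phi_l(y_1,\ldots,y_l).
\end{equation}
The cyclic group $G=\mu_{m^n}$ therefore acts on every $W_l$ by $y_j\mapsto\zeta^{a_j}y_j.$ On products we always let it act diagonally.

\begin{claim}\label{claim:W}\mbox{}
\begin{enumerate}
\item $W_l$ is smooth. For $l\ge2$ it is irreducible, and the zero scheme of $y_l$ on it is $W_{l-1}.$
\item For each $\omega\in\mu_m,$ some element of $G$ multiplies $y_l$ by $\omega$ and fixes $y_1,\ldots,y_{l-1}.$ In particular, $G$ is transitive on the $m$ points of $W_1.$
\end{enumerate}
\end{claim}

\begin{proof}
Differentiating \eqref{eq:weights} at $\tau=1$ gives $\sum_j a_jy_j\,\partial\phi_l/\partial y_j=m^n\phi_l,$ which proves smoothness. For $l\ge2$ the polynomial $\phi_{l-1}-1$ is thus squarefree, and it is not divisible by $y_{l-1}.$ So $y_{l-1}y_l^m+(\phi_{l-1}-1)$ is irreducible by Eisenstein's criterion.

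For (2), note that $m^{n-l+1}$ divides $a_j$ for $j<l,$ while $a_l\equiv\pm m^{n-l}$ modulo $m^{n-l+1}.$ The subgroup $\mu_{m^{n-l+1}}$ then supplies the required elements.
\end{proof}

For a scheme $M$ of finite type over $\C,$ put
\[
K(M)=\bigoplus_{T}\C(T)^*/\C^*,
\]
where $T$ runs over the subvarieties of $M.$ Taking divisors is a homomorphism from $K(M)$ to the group of cycles on $M.$ When $G$ acts on $M$ it acts on $K(M),$ and we call a cycle \emph{$G$-principal} if it is the divisor of an element of $K(M)^G.$ Since we work modulo constants, the functions appearing in such an element are eigenfunctions for the stabilizers of their subvarieties, and need not be invariant.

\begin{definition}
For $l\ge2,$ a correspondence on $W_l$ is \emph{negligible} if it is congruent modulo $m$ to the sum of a $G$-principal correspondence and a $G$-invariant degenerate one. A correspondence on $W_1,$ meaning a zero-cycle on $W_1\times W_1,$ is \emph{negligible} if it is congruent modulo $m$ to a multiple of $[W_1\times W_1].$
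\end{definition}

Negligible correspondences form a group which is preserved by exchanging the two factors. The second proposition transfers a relation from $X$ to $W_n.$

\begin{proposition}[Degeneration]\label{prop:degeneration}
Let $X$ and $B$ be as in theorem \ref{thm:detailed}. If $X$ has a $\delta$-relation with $\delta<\gon(B),$ then $W_n$ has a $G$-invariant negligible correspondence $\Gamma\ge\Delta$ of degree at most $\delta.$
\end{proposition}

If $f$ is a regular function on $M$ and $Z\subset M$ is a subvariety, set $f\cdot[Z]=\dv(f|_Z)$ when $f|_Z\ne0$ and $f\cdot[Z]=0$ otherwise. We extend this linearly to all cycles. For a cycle $Z$ and a closed subset $M'\subset M,$ let $Z|_{M'}$ be the part of $Z$ made up of the components contained in $M'.$ For $l\ge2$ and a correspondence $\Gamma$ on $W_l,$ define a correspondence on $W_{l-1}$ by
\[
\sigma(\Gamma)=(y_l\cdot\Gamma)|_{W_{l-1}\times W_{l-1}},
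\]
where $y_l$ is the last coordinate on the first factor.

\begin{proposition}[Passing to the fixed locus]\label{prop:fixed}
For $2\le l\le n,$ if $\Gamma$ is a negligible correspondence on $W_l$ then $\sigma(\Gamma)$ is negligible.
\end{proposition}

\subsection{Proof idea}
We degenerate $X$ to the variety $\phi_n(y)=t,$ which is fibered over $B.$ Here $t$ is a function on $B$ with a simple zero. Curves of small gonality can't dominate $B,$ so a $\delta$-relation takes place inside the fibers. After extracting a root of $t$ all the fibers become $W_n,$ and letting $t$ tend to zero makes the relation invariant under the monodromy group $G.$

The group $G$ is cyclic, so a single curve is enough to produce it however large $n$ is. On the other hand its subgroups have the fixed loci $W_n\supset W_{n-1}\supset\ldots\supset W_1,$ each a divisor in the previous one. We carry the relation down this chain modulo $m.$ The error terms at each step come from the quotient $W_l/\mu_m,$ and they do no harm because this quotient is equivariantly birational to an affine space with a linear action. On $W_1$ it remains to count $m$ points.

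Specializing a relation for the diagonal is the method of Voisin \cite{Voisin} and of Colliot-Th\'el\`ene and Pirutka \cite{CTP}, and we follow Lange and Schreieder \cite{LS} in doing so on open varieties. Bounding the degree of a map to a ruled variety through one component of a degeneration is the strategy of \cite{Kollar,CS}. Cycles on a fixed locus, taken modulo the order of the group, appear in Haution's degree formula for involutions \cite{Haution}. For the link between twisted forms and equivariant decompositions of the diagonal, see Kresch and Tschinkel \cite{KT}.

\section{Proof of theorem \ref{thm:detailed}}

Besides the three propositions, we use the elementary lemma \ref{lem:degree} from the next section.

\begin{proof}[Proof of theorem \ref{thm:detailed}]
Suppose there is a map as in the theorem of degree $\delta<\gon(B).$ We must show that $\delta\ge m.$ We claim that for each $1\le l\le n$ there is a $G$-invariant negligible correspondence $\Gamma_l$ on $W_l$ with
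\[
\Gamma_l\ge\Delta,\qquad p_*\Gamma_l\le\delta[W_l].
\]
Propositions \ref{prop:relation} and \ref{prop:degeneration} give this for $l=n.$

Suppose $\Gamma_l$ is given for some $l\ge2.$ Its degenerate components form an invariant correspondence, which is negligible. After removing them we may assume that every component of $\Gamma_l$ dominates both factors. Put $\Gamma_{l-1}=\sigma(\Gamma_l).$ This is invariant because $y_l$ is an eigenfunction, and it is negligible by proposition \ref{prop:fixed}. Since $\sigma$ preserves effectivity and $\sigma(\Delta)=\Delta,$ we have $\Gamma_{l-1}\ge\Delta.$ Finally, lemma \ref{lem:degree}(1) gives
\[
p_*\Gamma_{l-1}\le p_*(y_l\cdot\Gamma_l)\le\delta[W_{l-1}].
\]
The claim follows by descending induction.

Each coefficient of $p_*\Gamma_1$ lies between $1$ and $\delta.$ It is also divisible by $m,$ since $\Gamma_1$ is negligible and $p_*[W_1\times W_1]=m[W_1].$ Hence $\delta\ge m.$
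\end{proof}

\section{Some results on cycles and curves}

\subsection{Cutting cycles by a function}
The first lemma controls the degree and the degeneracy of $f\cdot[Z].$

\begin{lemma}\label{lem:degree}
Let $M'$ be a smooth variety and $f$ a regular function on $M'$ whose zero scheme $M'_0$ is a smooth divisor. Let $p:M\to M'$ be a morphism and $Z\subset M$ a subvariety, and regard $f$ as a function on $M.$
\begin{enumerate}
\item If $Z\to M'$ is dominant and generically finite of degree $e,$ then $p_*(f\cdot[Z])\le e[M'_0].$
\item If $Z$ doesn't dominate $M'$ and $f|_Z\neq0,$ then $Z\cap\{f=0\}$ dominates no component of $M'_0.$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be a component of $M_0'.$ In (1), the coefficient of $D$ is $\sum_w w(f)[\kappa(w):\C(D)].$ Here $w$ runs over the valuations given by the prime divisors of the normalization of $Z$ which dominate $D,$ and $\kappa(w)$ is the residue field. These are distinct extensions of $\ord_D$ to $\C(Z),$ with ramification indices $w(f),$ so the sum is at most $e.$

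In (2), the closure of $p(Z)$ is a proper subvariety of $M'.$ If it contained $D$ it would equal $D,$ and $f$ would vanish on $Z.$
\end{proof}

Next we record how $f$ cuts a principal cycle. We need the functions to be canonical, in order to keep track of the group action.

\begin{lemma}\label{lem:tame}
Let $f$ be a regular function on $M$ with zero locus $M_0.$ There is a homomorphism $\partial_f:K(M)\to K(M_0)$ such that
\[
f\cdot\dv(\xi)=\dv(\partial_f\xi).
\]
For $\varphi\in\C(T)^*,$ the element $\partial_f\varphi$ is trivial if $f|_T=0,$ and otherwise it consists of functions on the components of $T\cap M_0.$ If $G$ acts on $M$ and $f$ is an eigenfunction then $\partial_f$ is equivariant, so cutting by $f$ takes $G$-principal cycles on $M$ to $G$-principal cycles on $M_0.$
\end{lemma}

\begin{proof}
Suppose $f|_T\ne0.$ For a subvariety $Z\subset T$ of codimension one consider the tame symbol
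\[
\psi_Z=\prod_{w}N_{\kappa(w)/\C(Z)}\left(\overline{\varphi^{w(f)}f^{-w(\varphi)}}\right)\in\C(Z)^*/\C^*,
\]
where $w$ runs over the prime divisors above $Z$ in the normalization of $T.$ The Gersten sequence in Milnor $K$-theory is a complex \cite[Lemma 3.3]{Rost}, which here says that $\sum_Z\dv(\psi_Z)=0.$ When $Z\not\subset M_0$ we have $\psi_Z=(f|_Z)^{-\ord_Z(\varphi)}.$ Therefore
\[
f\cdot\dv(\varphi)=\sum_{Z\subset M_0}\dv(\psi_Z),
\]
and we define $\partial_f\varphi=(\psi_Z)_{Z\subset M_0}.$ Multiplying $\varphi$ or $f$ by a constant changes each $\psi_Z$ by a constant. So $\partial_f$ is well defined on $K(M)$ and depends only on $\C^*f,$ which gives the equivariance.
\end{proof}

\subsection{Invariant cycles on affine space}
The usual proof that every cycle on $M\times\A^1$ is rationally equivalent to a pullback \cite[Proposition 1.9]{Fulton} respects the group action.

\begin{lemma}\label{lem:affine}
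Let $G$ act on $M,$ and let it act on $\A^k$ by diagonal matrices. Every invariant $j$-cycle on $M\times\A^k$ is the sum of a $G$-principal cycle and a cycle $Z\times\A^k,$ where $Z$ is an invariant $(j-k)$-cycle on $M.$
\end{lemma}

\begin{proof}
The product of a $G$-principal cycle with $\A^1$ is $G$-principal, so by induction we may take $k=1.$ Let $x$ be the coordinate on $\A^1.$ Let $P\subset M\times\A^1$ be a subvariety and $M_P$ the closure of its image in $M.$ If $P\ne M_P\times\A^1$ then $x|_P$ is algebraic over $\C(M_P).$ Its minimal polynomial is a rational function $\chi_P$ on $M_P\times\A^1,$ and $\dv(\chi_P)-[P]$ is a pullback from $M.$

Since $x$ is an eigenfunction, $P\mapsto\chi_P$ is equivariant as a map to $K(M\times\A^1).$ Given an invariant cycle $\sum c_P[P],$ we subtract the $G$-principal cycle $\sum c_P\dv(\chi_P),$ where the sum is over those $P$ for which $\chi_P$ is defined. What remains is invariant and is a pullback from $M.$
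\end{proof}

\subsection{Gonality and specialization}
It is well known that gonality can only drop under specialization. We include the form that we use.

\begin{lemma}\label{lem:gonality}
Let $C$ be a curve over a field $F\supset\C,$ and let $w$ be a discrete valuation on $F(C)$ which is trivial on $\C$ and nontrivial on $F.$ Write $\kappa$ for the residue field of $F.$ If $\kappa(w)$ is the function field of a curve $C_0$ over $\kappa,$ then $\gon(C_0)\le\gon(C).$
\end{lemma}

\begin{proof}
Extend $w$ to a compositum $F'=F(C)\overline F,$ and choose $s\in F'$ with $[F':\overline F(s)]=\gon(C).$ Both $F'$ and $\overline F$ have value group $\Q.$ So every unit of $w$ in $\overline F(s)$ is a product of a unit in $\overline F$ and of integer powers of units of the form $(s-\alpha)/\beta,$ with $\alpha,\beta\in\overline F.$ The residue field of $\overline F(s)$ is transcendental over $\overline\kappa,$ so one of the units $(s-\alpha)/\beta$ has a transcendental residue $s_0.$ Then $w$ is the Gauss valuation with respect to this unit, and the residue field of $\overline F(s)$ is $\overline\kappa(s_0).$ The residue field of $F'$ has degree at most $\gon(C)$ over $\overline\kappa(s_0),$ and it contains the function field of a component of $(C_0)_{\overline\kappa}.$
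\end{proof}

\section{Proof of proposition \ref{prop:relation}}

We pull back a line joining the image of the generic point to a point with constant coordinates.

\begin{proof}[Proof of proposition \ref{prop:relation}]
Choose dense open sets $U\subset X\times\A^a$ and $U'\subset Y\times\A^{a+1}$ such that the given map restricts to a finite \'etale morphism $\pi:U\to U'$ of degree $\delta.$ Let $F=\C(X)$ and let $\eta\in X(F)$ be the generic point. We identify $X_F$ with the generic fiber of the first projection $X\times X\to X,$ so that the closure of $\eta$ is $\Delta.$

Pick $c\in\C^a$ with $(\eta,c)\in U(F)$ and write $\pi(\eta,c)=(y,z).$ The fiber of $U'$ over $y\in Y(F)$ is a nonempty open subset of $\A^{a+1}_F,$ so it contains a point $z_0\in\C^{a+1}$ with $z_0\ne z.$ Let $D\subset X$ be the closure of the projection of $\pi^{-1}(Y\times\{z_0\}).$ Then $\dim D\le\dim Y<n.$

Let $\ell\subset\{y\}\times\A^{a+1}_F$ be the line through $z$ and $z_0,$ and let $\lambda$ be a rational function of degree one on $\ell$ with its zero at $z$ and its pole at $z_0.$ Let $C$ be the connected component of $\pi_F^{-1}(\ell\cap U'_F)$ containing $(\eta,c),$ and let $\overline C$ be its smooth completion. Since $X$ is projective, the projection to $X_F$ extends to a morphism $h:\overline C\to X_F.$

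The function $\lambda$ has degree at most $\delta$ on $\overline C.$ All of its zeros and poles lie on $C,$ because $C$ is finite over $\ell\cap U'_F.$ One of the zeros is mapped by $h$ to $\eta,$ and all the poles are mapped into $D_F.$ In particular $h$ is not constant, and $h(\overline C)$ is a curve of gonality at most $\delta.$ If $\varphi$ is the norm of $\lambda$ to this curve, then
\[
\dv(\varphi)=h_*(\text{zeros of }\lambda)-h_*(\text{poles of }\lambda).
\]
Let $T$ and $\Gamma$ be the closures in $X\times X$ of $h(\overline C)$ and of the first term on the right. Then $\Gamma\ge\Delta$ and $\deg(\Gamma)\le\delta.$ Regarding $\varphi$ as a function on $T,$ every component of $\Gamma-\dv(\varphi)$ either lies in $X\times D$ or fails to dominate the first factor. This is a $\delta$-relation.
\end{proof}

\section{Proof of proposition \ref{prop:degeneration}}

We first construct the degeneration. Choose linear forms $x_0,x_1$ such that $t=x_1/x_0$ has a simple zero at a smooth point $b_0$ of $B.$ Let $u_1,\ldots,u_n$ be the equations of the given hyperplanes, divided by $x_0.$ Let $s$ be a section of $L(-d)$ which doesn't vanish identically on $B.$

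By transversality there is a smooth open set $V^\circ\subset V$ on which $x_0,x_1,s$ have no zeros, such that $u=(u_1,\ldots,u_n):V^\circ\to\A^n$ is smooth and $u^{-1}(0)$ is a nonempty open subset $B^\circ$ of $B.$ We trivialize $L$ on $V^\circ$ by $sx_0^d.$ Every polynomial of degree at most $d$ in $t,u_1,\ldots,u_n$ is then a global section of $L.$ Put
\[
E=\{(b,y)\in B^\circ\times\A^n:\phi_n(y)=t(b)\}.
\]
By \eqref{eq:weights} and claim \ref{claim:W}, the morphism $E\to B^\circ$ is smooth with fibers isomorphic to $W_n.$ So $E$ is a smooth variety of dimension $n.$

\begin{lemma}\label{lem:special}
If a very general $X\in|L|$ has a $\delta$-relation, then so does $E.$
\end{lemma}

\begin{proof}
Let $k\subset\C$ be a countable algebraically closed field over which all the data above are defined. Since $X$ is very general, it has an equation $g$ whose coordinates in a $k$-basis of $H^0(V,L)$ are algebraically independent over $k.$ Let $\varepsilon$ be an indeterminate. The coordinates of
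\[
g_\varepsilon=\varepsilon u_1^m+u_1u_2^m+\ldots+u_{n-1}u_n^m-\varepsilon^dt+\varepsilon^{d+1}g
\]
are also algebraically independent over $k.$ So there is a $k$-isomorphism of fields $\C\to\overline{\C(\varepsilon)}$ which carries $g$ to $g_\varepsilon.$ It follows that $\{g_\varepsilon=0\}$ is integral and has a $\delta$-relation over $\overline{\C(\varepsilon)}.$

Consider the subscheme of $V^\circ\times\A^n\times\A^1$ given in the variables $(v,y,\varepsilon)$ by
\[
u(v)=\varepsilon y,\qquad\phi_n(y)-t(v)+\varepsilon g(v)=0.
\]
For $\varepsilon\ne0,$ eliminating $y$ identifies its fiber with $V^\circ\cap\{g_\varepsilon=0\}.$ Its fiber at $\varepsilon=0$ is $E,$ which is smooth of the expected dimension. So the projection to the $\varepsilon$-line is smooth along $E,$ and we restrict to the open set where it is smooth.

The subvarieties and functions in our $\delta$-relation are defined over a finite extension of $\C(\varepsilon).$ After the corresponding base change we have a smooth morphism of varieties $\cX\to S,$ where $S$ is a smooth curve, whose generic fiber has a $\delta$-relation and whose fiber over some point $0\in S$ is $E.$ Shrinking $S,$ we may choose a regular function $\varpi$ on it with divisor $[0].$

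Take the closures in $\cX\times_S\cX$ of all the subvarieties in the relation. Then \eqref{eq:relation} continues to hold up to cycles supported in closed fibers over $S,$ and these vanish upon cutting by $\varpi.$ By lemma \ref{lem:tame} we obtain an equality on $E\times E,$
\[
\varpi\cdot\Gamma=\varpi\cdot\Gamma_0+\sum_i\dv(\partial_\varpi\varphi_i).
\]
We have $\varpi\cdot\Gamma\ge\Delta.$ Lemma \ref{lem:degree}, applied to the two projections to $\cX,$ shows that $\deg(\varpi\cdot\Gamma)\le\delta$ and that $\varpi\cdot\Gamma_0$ is degenerate.

The element $\partial_\varpi\varphi_i$ consists of functions on the components $Z$ of $T_i\cap(E\times E).$ If $Z$ doesn't dominate the first factor, its contribution is degenerate. If it does, its generic fiber is a curve over $\C(E).$ A prime divisor above $Z$ in the normalization of $T_i$ gives a valuation on $\C(T_i)$ lying over the valuation $\ord_E$ of $\C(\cX).$ The curve defined by its residue field has gonality at most $\delta$ by lemma \ref{lem:gonality}, and it dominates the generic fiber of $Z.$ So we have a $\delta$-relation on $E.$
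\end{proof}

The next step is the only place where the gonality of $B$ is used.

\begin{lemma}\label{lem:vertical}
If $E$ has a $\delta$-relation with $\delta<\gon(B),$ then it has one in which $\Gamma,\Gamma_0$ and all the $T_i$ are supported on $E\times_BE.$
\end{lemma}

\begin{proof}
Let $F=\C(E)$ and let $\beta\in B(F)$ be the point defined by $E\to B.$ The generic fiber of $E\times_BE$ over the first factor is the fiber of $E_F\to B_F$ over $\beta.$ The generic fiber of $T_i$ is a curve in $E_F$ whose gonality is less than $\gon(B),$ so its image in $B_F$ is a closed point. If this point is $\beta$ then $T_i\subset E\times_BE.$ Otherwise $T_i\cap(E\times_BE)$ doesn't dominate the first factor, and $\dv(\varphi_i)|_{E\times_BE}$ is degenerate. It therefore suffices to keep only the components contained in $E\times_BE$ on both sides of \eqref{eq:relation}.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:degeneration}]
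By the two lemmas, $E$ has a $\delta$-relation supported on $E\times_BE.$ Let $B'=B^\circ\cup\{b_0\}$ and
\[
\widetilde B=\{(b,\tau)\in B'\times\A^1:\tau^{m^n}=t(b)\}.
\]
This is a smooth irreducible curve on which $\tau$ has a single zero, and that zero is simple. Let $\zeta\in G$ act on it by $\tau\mapsto\zeta^{-1}\tau.$ By \eqref{eq:weights}, the formula
\[
(y,b,\tau)\mapsto(b,\tau^{a_1}y_1,\ldots,\tau^{a_n}y_n)
\]
identifies $W_n\times\widetilde B$ with $E\times_B\widetilde B$ away from $\tau=0.$ Using it on both factors gives a $G$-invariant \'etale morphism
\[
W_n\times W_n\times(\widetilde B\setminus\{\tau=0\})\to E\times_BE.
\]

Pull back the relation along this morphism and take closures in $W_n\times W_n\times\widetilde B.$ Up to a cycle supported on $\tau=0,$ we get
\[
\widetilde\Gamma=\widetilde\Gamma_0+\dv(\xi),
\]
where $\widetilde\Gamma,\widetilde\Gamma_0$ and $\xi$ are $G$-invariant. Here $\widetilde\Gamma\ge\Delta\times\widetilde B$ has degree at most $\delta$ under the first projection to $W_n\times\widetilde B,$ and no component of $\widetilde\Gamma_0$ dominates $W_n\times\widetilde B$ under both projections.

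Now cut by the eigenfunction $\tau.$ By lemma \ref{lem:degree}, the invariant correspondence $\tau\cdot\widetilde\Gamma\ge\Delta$ on $W_n$ has degree at most $\delta,$ and the invariant correspondence $\tau\cdot\widetilde\Gamma_0$ is degenerate. Their difference is $G$-principal by lemma \ref{lem:tame}. Hence $\tau\cdot\widetilde\Gamma$ is negligible.
\end{proof}

\section{Proof of proposition \ref{prop:fixed}}

Fix $2\le l\le n$ and abbreviate $W=W_l$ and $D=W_{l-1}.$ Let $y$ and $y'$ be the last coordinates on the first and second factors of $W\times W.$ The group $\mu_m$ acts on $W$ by scaling the last coordinate, and the quotient is
\[
Q=\{(z,u)\in\A^{l-1}\times\A^1:\phi_{l-1}(z)+z_{l-1}u=1\},
\]
where $u$ is the $m$-th power of that coordinate. The action of $G$ descends to $Q.$ The function $u$ is an eigenfunction, and we identify its zero locus with $D.$ We start with the cycles that come from the quotient.

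\begin{lemma}\label{lem:quotient}
If $Z$ is an invariant $(l-1)$-cycle on $D\times Q,$ then the correspondence $u\cdot Z$ on $D$ is negligible.
\end{lemma}

\begin{proof}
Put $h=1-\phi_{l-1}(z).$ This is an invariant function on $\A^{l-1}$ with zero scheme $D.$ The projection $Q\to\A^{l-1}$ is an equivariant isomorphism over the open set $z_{l-1}\ne0,$ and there $u=h/z_{l-1}.$ Restrict $Z$ to this open set and let $Z'$ be its closure in $D\times\A^{l-1}.$ Then $u\cdot Z-h\cdot Z'$ is invariant and is supported on $D\times(D\cap\{z_{l-1}=0\}).$ It is therefore degenerate if $l\ge3,$ and zero if $l=2.$

By lemma \ref{lem:affine}, $Z'$ is the sum of a $G$-principal cycle and $Z''\times\A^{l-1},$ where $Z''$ is an invariant zero-cycle on $D.$ By lemma \ref{lem:tame}, $h\cdot Z'$ is then the sum of a $G$-principal cycle on $D\times D$ and $Z''\times D.$ If $l\ge3$ the second summand is degenerate. If $l=2$ the first summand vanishes because $D$ is finite, and the second is a multiple of $[D\times D]$ because $G$ is transitive on $D.$
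\end{proof}

\begin{lemma}\label{lem:one-sided}
If $Z$ is a $G$-principal $(l-2)$-cycle on $D\times W$ or on $W\times D,$ then $Z|_{D\times D}$ is negligible.
\end{lemma}

\begin{proof}
By symmetry we may work on $D\times W.$ Write $Z=\dv(\psi),$ where $\psi$ is an invariant element of $K(D\times W)$ consisting of functions on subvarieties of dimension $l-1.$ The subvarieties inside $D\times D$ contribute a $G$-principal cycle on $D\times D,$ which is negligible. So we may assume that none of them occur.

Let $\pi:D\times W\to D\times Q$ be the quotient map, so that $\pi^*u=(y')^m.$ It is finite, and it maps the reduced preimage of $\{u=0\}=D\times D$ isomorphically onto $D\times D.$ Hence
\begin{equation}\label{eq:push}
Z|_{D\times D}=(\pi_*Z)|_{D\times D}=\dv(\pi_*\psi)|_{D\times D},
\end{equation}
where $\pi_*\psi$ is defined by taking norms.

We compute $\pi_*\psi$ on an $(l-1)$-dimensional subvariety $P\subset D\times Q$ with $u|_P\ne0.$ Over the generic point of $P$ the map $\pi$ is a $\mu_m$-torsor. So $\pi^{-1}(P)$ has $m/e$ components for some divisor $e$ of $m,$ and $\mu_m$ permutes them transitively. If $\widetilde P$ is one of them, then $\C(\widetilde P)=\C(P)(y')$ is a Galois extension of $\C(P)$ with group $\mu_e.$

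By claim \ref{claim:W}(2), the action of $\mu_m$ on $D\times W$ is induced by elements of $G,$ since these elements fix $D$ pointwise. The function $\psi_{\widetilde P}$ is therefore an eigenfunction for $\mu_e,$ and
\[
\psi_{\widetilde P}=(y')^{c(P)}\theta_P,\qquad 0\le c(P)<e,\quad\theta_P\in\C(P)^*.
\]
By invariance, the same formula holds up to a constant on every other component of $\pi^{-1}(P).$ Multiplying the norms from all the components, we find that up to a constant
\[
(\pi_*\psi)_P=u^{c(P)}\theta_P^m.
\]

The integer $c(P)$ is determined by the character through which $\mu_e$ acts on $\psi_{\widetilde P}.$ As $G$ is abelian and $\psi$ is invariant, $c$ is constant on $G$-orbits. So $Z'=\sum_Pc(P)[P]$ is an invariant cycle, and $\dv(\pi_*\psi)\equiv u\cdot Z'$ modulo $m.$ The cycle $u\cdot Z'$ is supported on $D\times D,$ so \eqref{eq:push} gives $Z|_{D\times D}\equiv u\cdot Z'$ modulo $m.$ This is negligible by lemma \ref{lem:quotient}.
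\end{proof}

\begin{proof}[Proof of proposition \ref{prop:fixed}]
The map $\sigma(\Gamma)=(y\cdot\Gamma)|_{D\times D}$ is additive, so it preserves congruences modulo $m.$ We may therefore treat the $G$-principal and the invariant degenerate correspondences separately.

If $\Gamma$ is $G$-principal, then $y\cdot\Gamma$ is a $G$-principal cycle on $D\times W$ by lemma \ref{lem:tame}. So $\sigma(\Gamma)$ is negligible by lemma \ref{lem:one-sided}.

If $\Gamma$ is invariant and degenerate, we may assume that it is the sum of the subvarieties in a single $G$-orbit. There are three cases.
\begin{enumerate}
\item The orbit lies in $D\times W.$ Then $y\cdot\Gamma=0.$
\item The orbit lies in $W\times D$ but not in $D\times W.$ The restrictions of the eigenfunction $y$ to its members form an invariant element of $K(W\times D),$ whose divisor is $y\cdot\Gamma.$ So $\sigma(\Gamma)$ is negligible by lemma \ref{lem:one-sided}.
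\item The orbit lies in neither. Then neither $y$ nor $y'$ vanishes identically on any of its members. Apply lemma \ref{lem:degree}(2) to a projection under which they are not dominant, with the corresponding function $y$ or $y'.$ It shows that no component of $\sigma(\Gamma)$ dominates a component of $D$ under that projection. The invariant correspondence $\sigma(\Gamma)$ is thus degenerate if $l\ge3,$ and zero if $l=2.$
\end{enumerate}
In every case $\sigma(\Gamma)$ is negligible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDELU} F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld and B. Ullery. Measures of irrationality for hypersurfaces of large degree. \emph{Compos. Math.}, 153:2368--2393, 2017.

\bibitem{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka and Z. Zhang. Stable irrationality of quartic hypersurfaces. arXiv:2611.15702, 2026.

\bibitem{BY} L. Braune and T. Yoshino. On the degree of irrationality of complete intersections. arXiv:2208.11260, 2022.

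\bibitem{CM} N. Chen and O. Martin. A primer on measures of irrationality. arXiv:2509.03783, 2025.

\bibitem{CS} N. Chen and D. Stapleton. Fano hypersurfaces with arbitrarily large degrees of irrationality. \emph{Forum Math. Sigma}, 8:e24, 2020.

\bibitem{CTP} J.-L. Colliot-Th\'el\`ene and A. Pirutka. Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 49:371--397, 2016.

\bibitem{DM} O. Debarre and L. Manivel. Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete. \emph{Math. Ann.}, 312:549--574, 1998.

\bibitem{Fiammengo} E. Fiammengo. Hypersurfaces that are far from ruled. arXiv:2611.22972, 2026.

\bibitem{Fulton} W. Fulton. \emph{Intersection theory}. Springer, second edition, 1998.

\bibitem{Haution} O. Haution. Involutions of varieties and Rost's degree formula. \emph{J. Reine Angew. Math.}, 745:231--252, 2018.

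\bibitem{Hotchkiss} J. Hotchkiss. The rationality problem for hypersurfaces of degree at least five. arXiv:2610.10509, 2026.

\bibitem{Kollar} J. Koll\'ar. Nonrational hypersurfaces. \emph{J. Amer. Math. Soc.}, 8:241--249, 1995.

\bibitem{KT} A. Kresch and Yu. Tschinkel. Linearizability notions in equivariant birational geometry. arXiv:2606.10965, 2026.

\bibitem{LS} J. Lange and S. Schreieder. On the rationality problem for low degree hypersurfaces. \emph{Forum Math. Pi}, 13:e25, 2025.

\bibitem{Lazarsfeld} R. Lazarsfeld. Lectures on linear series. In \emph{Complex algebraic geometry}, IAS/Park City Math. Ser. 3, pages 161--219. Amer. Math. Soc., 1997.

\bibitem{LX} J. Liang and S. Xu. Decompositions of the diagonal of complete intersections in products of projective spaces. arXiv:2611.18966, 2026.

\bibitem{PS} K. Paranjape and V. Srinivas. Unirationality of the general complete intersection of small multidegree. In \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque 211, 1992.

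\bibitem{Rost} M. Rost. Chow groups with coefficients. \emph{Doc. Math.}, 1:319--393, 1996.

\bibitem{Schreieder} S. Schreieder. Stably irrational hypersurfaces of small slopes. \emph{J. Amer. Math. Soc.}, 32:1171--1199, 2019.

\bibitem{SU} D. Stapleton and B. Ullery. The degree of irrationality of hypersurfaces in various Fano varieties. \emph{Manuscripta Math.}, 161:377--408, 2020.

\bibitem{Voisin} C. Voisin. Unirational threefolds with no universal codimension 2 cycle. \emph{Invent. Math.}, 201:207--237, 2015.

\bibitem{Yang} R. Yang. On irrationality of hypersurfaces in $\P^{n+1}.$ \emph{Proc. Amer. Math. Soc.}, 147:971--976, 2019.

\end{thebibliography}

\end{document}
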